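\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}

\def\R{\mathbb{R}}
\def\Dt{\partial_t}
\def\eb{\varepsilon}
\def\Cal{\mathcal}
\def\dist{\operatorname{dist}}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{example}[proposition]{Example}
\numberwithin{equation}{section}

\title[Smooth inertial forms for Navier--Stokes equations]
{Smooth inertial forms for the Navier--Stokes equations on spheres of arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the bounded long-time dynamics of the Navier--Stokes equations on the sphere $S^d$, $d\ge2$, is described exactly by a finite system of ODEs of any prescribed finite smoothness. The viscosity and the smooth stationary force are arbitrary, and every bounded solution is exponentially tracked by a solution of this system. For $d=2$ this covers all solutions. For $d=3$ it follows that the weak global attractor lies on a finite-dimensional Lipschitz graph if and only if it is regular, and that it then lies on a $C^n$-graph for every $n$. The proof combines averaging along geodesics with a Newton iteration which gains one derivative at each step.
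\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In 1948 Hopf \cite{Hopf} suggested that, after a transient, a viscous incompressible flow moves on a finite-dimensional manifold in its phase space, so that even turbulent regimes are governed by finitely many ODEs. The theory of attractors confirms a weak form of this hypothesis: a regular attractor has finite fractal dimension and can be projected one-to-one into a Euclidean space. However, the inverse of such a projection is in general only H\"older continuous, and the projected equations need not even have unique solutions, see \cite{T97,Z14}.

The strong form of the hypothesis is expressed by the notion of an inertial manifold (IM), due to Foias, Sell and Temam \cite{FST}. This is a finite-dimensional invariant Lipschitz manifold which attracts all solutions exponentially. The system of ODEs on it is called an inertial form (IF). Two obstacles have separated this notion from the Navier--Stokes equations, for which it was intended.

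The first one is existence. For a nonlinearity which contains a derivative, the classical construction needs eigenvalues $\lambda_N$ of the linear part such that
\begin{equation}\label{sg}
\lambda_{N+1}-\lambda_N>L\,(\lambda_{N+1}^{1/2}+\lambda_N^{1/2}),
\end{equation}
where $L$ is a Lipschitz constant. At large Reynolds numbers this fails even on spheres, whose spectral gaps are unusually large. The attempts to circumvent \eqref{sg} by the Kwak transform contained an error, see \cite{KZ-Kwak}. The problem on $S^2$ has just been solved by Ingimarson, Kukavica and Xu \cite{IKX}, who work with the scalar vorticity equation. For $d\ge3$ the only result known to us is that of Vu and Nguyen \cite{VN}, which assumes \eqref{sg} and concerns a neighbourhood of a periodic solution driven by a small force.

The second obstacle is smoothness. Because of resonances an IM is usually no better than $C^{1,\eb}$, see \cite{CLS}; the graph over $N$ degrees of harmonics in \cite{IKX} is of class $C^{1,1/N}$. This is too little for normal forms and bifurcation theory. Kostianko and Zelik \cite{KZ} discovered that one can do better by placing the IM inside a larger manifold which need not be invariant. They obtained $C^n$-smooth IFs for every $n$ when the nonlinearity loses no derivatives and $\limsup(\lambda_{N+1}-\lambda_N)=\infty$, and they asked what happens for equations which violate the spectral gap condition. Niu, Li, Sun and Yang \cite{NLSY} extended their method to the one-dimensional Burgers equation.

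In this paper we remove both obstacles on spheres of every dimension. Consider
\begin{equation}\label{NS}
\Dt u+\nu\Delta_Hu+\nabla_uu+\nabla\pi=f,\qquad \operatorname{div}u=0
\end{equation}
on the unit sphere $S^d$, where $\Delta_H\ge0$ is the Hodge Laplacian, $\nu>0$, and $f$ is a smooth time-independent vector field. Let $H$ be the space of divergence-free $L^2$-fields, $\Pi$ the Leray projector, $A=\nu\Delta_H|_H$ and $F(u)=\Pi(f-\nabla_uu)$. We write $H^s$ for the Sobolev spaces of divergence-free fields, $P_N$ for the orthoprojector onto the span $H_N$ of the first $N$ eigenvectors of $A$, and $Q_N=1-P_N$. Finally, let $\Cal K_R$ be the union of all smooth trajectories of \eqref{NS} which are defined for all $t\in\R$ and satisfy $\sup_t\|u(t)\|_{L^\infty}\le R$. Our main result is the following.

\begin{theorem}\label{ThA}
Let $d\ge2$. For all $R,\theta>0$, $n\in\mathbb N$ and $s>d/2$ there exist $N$ and $h\in C^n(H_N,Q_NH^s)$ such that the $C^n$-smooth system of ODEs
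\begin{equation}\label{IF}
\frac{d}{dt}p+Ap=P_NF(p+h(p)),\qquad p\in H_N\cong\R^N,
\end{equation}
has the following properties.

1) The set $\Cal K_R$ lies on the graph of $h$, and $P_N$ conjugates the Navier--Stokes flow on $\Cal K_R$ with the restriction of \eqref{IF} to $P_N\Cal K_R$.

2) For every smooth solution $u$ of \eqref{NS} with $\sup_{t\ge0}\|u(t)\|_{L^\infty}\le R$ there is a solution $p(t)$, $t\ge t_0$, of \eqref{IF} such that $p+h(p)$ is an exact solution of \eqref{NS} and
$$
\|u(t)-p(t)-h(p(t))\|_{H^s}\le C_ue^{-\theta t},\qquad t\ge t_0 .
$$

3) If $\Cal K_R$ uniformly attracts a neighbourhood of itself in $H^s$, then $P_N\Cal K_R$ is asymptotically stable for \eqref{IF}.
\end{theorem}

No smallness is assumed. In two dimensions all solutions are eventually smooth and bounded, and we obtain an unconditional statement.

\begin{corollary}\label{CorB}
For $d=2$ and every $n$, the global attractor of \eqref{NS} lies on a finite-dimensional $C^n$-graph, and every solution is exponentially tracked by a solution of a $C^n$-smooth system \eqref{IF}. Moreover, the flow on the attractor is conjugate to the flow on the global attractor of a $C^n$ vector field on a Euclidean space.
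\end{corollary}

In three dimensions we do not know whether solutions are regular. It turns out that this is the only thing which can go wrong with Hopf's hypothesis. Let $\Cal A_w$ be the weak global attractor \cite{FT}, that is, the union of all Leray--Hopf trajectories which are defined for all $t\in\R$ and are bounded in $H$.

\begin{theorem}\label{ThC}
For $d=3$ the following statements are equivalent.

a) $\Cal A_w$ is bounded in $H^1$.

b) $\Cal A_w$ lies on the graph of a Lipschitz map $H_N\to Q_NH$ for some $N$.

c) For every $n$, $\Cal A_w$ lies on the graph of a $C^n$-map $h:H_N\to Q_NH$, the set $P_N\Cal A_w$ is asymptotically stable for the $C^n$-smooth system \eqref{IF}, and every Leray--Hopf solution is exponentially tracked by a solution of \eqref{IF}.
\end{theorem}

We deduce these results from an abstract theorem in which the gaps in the spectrum of $A$ are replaced by gaps for the \emph{linearized} equation. Its proof has two parts. The smooth graph is produced by Newton's method on the space of backward trajectories. A Newton step is insensitive, to first order, to the approximation from which it starts, and we show that it therefore gains one derivative. The idea of spending a new gap on each derivative comes from \cite{KZ}, but we need neither Taylor jets nor compatibility conditions. Exponential tracking is then obtained by a cut-off in a thin neighbourhood of the invariant set, in the spirit of the centre manifold theorems of Chow, Liu and Yi \cite{CLY} and of Bonatti and Crovisier \cite{BC}.

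On the sphere, the required gaps appear after a conjugation which replaces the transport term by a skew-symmetric operator commuting with $A$. This is Weinstein's averaging method \cite{W}. Removing a convective term by a change of variables is a known device in one space dimension \cite{KZ17}, and a reduction of the transport to a skew-symmetric operator within each degree of harmonics is the main point of \cite{IKX} on $S^2$. Here the conjugation is applied only to linear equations, which allows us to treat the pressure in any dimension. The abstract theorem also applies to an equation whose IM is obtained by spatial averaging, namely the hyperviscous Navier--Stokes system on the three-dimensional torus. For this equation it answers the question of \cite{KZ} mentioned above.

The paper is organized as follows. The abstract setting is introduced in \S\ref{s2}, and some facts on functions which are smooth off a compact set are collected in \S\ref{s3}. The abstract theorem is proved in \S\ref{s4}, and its hypothesis is verified for \eqref{NS} in \S\ref{s5}. The results stated above are deduced in \S\ref{s6}, where we also discuss further examples and the limits of the method.

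\section{Preliminaries I: Linearized equations with wide gaps}\label{s2}

Let $H$ be a real Hilbert space and let $A$ be a positive self-adjoint operator with compact inverse. We put $H^\sigma=D(A^{\sigma/2})$, with norm $\|\cdot\|_\sigma$, and $H^\infty=\bigcap_\sigma H^\sigma$. A set is bounded in $H^\infty$ if it is bounded in every $H^\sigma$. The symbols $P_N,Q_N,H_N$ have the same meaning as above. We study the equation
\begin{equation}\label{abs}
\Dt u+Au=F(u)
\end{equation}
under the following standing assumption.

\smallskip
\noindent{\bf (F)} There is $s_0\ge1$ such that, for every $s\ge s_0$, $F\in C^\infty(H^s,H^{s-1})$, and $F$ and its derivatives are bounded on bounded sets. For every $\sigma\ge0$, the map $u\mapsto F'(u)$ from $H^\infty$ to $\Cal L(H^\sigma,H^{\sigma-1})$ is continuous and bounded on bounded sets.
\smallskip

Equation \eqref{abs} then generates a smooth local semiflow in $H^s$, see \cite{Hen}. A \emph{regular invariant set} is a non-empty closed bounded subset of $H^\infty$ which is a union of trajectories defined for all $t\in\R$. It is compact in every $H^s$.

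For a Banach space $X$, let $C_\theta(X)$ be the space of continuous functions $w:\R_-\to X$ with finite norm $\sup_{t\le0}e^{\theta t}\|w(t)\|_X$. These spaces increase with $\theta$. A family $\Cal V\subset C^1(\R_-,H^\infty)$ is called \emph{bounded} if the values $V(t)$ and $\Dt V(t)$, $V\in\Cal V$, form a bounded subset of $H^\infty$. Given such a family and $C_0\ge0$, we call an operator function \emph{admissible} if it has the form
\begin{equation}\label{adm}
L(t)=\int_0^1F'\big(\tau V_1(t)+(1-\tau)V_2(t)\big)\,d\tau+K(t),\qquad V_1,V_2\in\Cal V,
\end{equation}
where $K\in C(\R_-,\Cal L(H))$ and $\|K(t)\|\le C_0$.

\begin{definition}\label{DefG}
Equation \eqref{abs} has \emph{wide gaps} if for every bounded $\Cal V$ and all $C_0,g>0$ there exist $N\ge g$, $\alpha\ge g$ and $C$ with the following property. For every admissible $L$, every $\theta\in[\alpha,\alpha+g]$, and all $y\in C_\theta(H)$, $\xi\in H_N$, the problem
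\begin{equation}\label{lin}
\Dt w+Aw=L(t)w+y(t),\quad t\le0,\qquad P_Nw(0)=\xi
\end{equation}
has a unique solution $w=\Cal G(y,\xi)\in C_\theta(H)$, and
$$
\|w\|_{C_\theta(H)}\le C\big(\|y\|_{C_\theta(H)}+|\xi|\big).
$$
\end{definition}

Solutions are understood in the mild sense. We call $[\alpha,\alpha+g]$ the \emph{window}. By uniqueness, $\Cal G(y,\xi)$ does not depend on which $\theta$ in the window is used.

\begin{lemma}\label{LemG}
Let \eqref{abs} have wide gaps.

1) If $K=0$ and $s\ge1$, then $\Cal G$ is bounded from $C_\theta(H^{s-1})\times H_N$ to $C_\theta(H^s)$, uniformly in $L$ and in $\theta$ from the window.

2) Let $G$ satisfy {\rm(F)}, and let $G':H^\infty\to\Cal L(H)$ be continuous and bounded on bounded sets. Then the equation with nonlinearity $F+G$ also has wide gaps.
\end{lemma}

\begin{proof}
We have $\|e^{-tA}\|_{H^{\sigma-1}\to H^{\sigma+1/2}}\le Ct^{-3/4}$. Applying Duhamel's formula finitely many times, we find
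$$
\|w(t)\|_s\le C\sup_{t-1\le\tau\le t}\big(\|w(\tau)\|_0+\|y(\tau)\|_{s-1}\big),
$$
which gives 1). For 2), include the contribution of $G'$ in $K$.
\end{proof}

\section{Preliminaries II: Functions smooth off a compact set}\label{s3}

Let $Z$ be a compact subset of an open ball $\Omega\subset\R^N$, and let $\varrho=\varrho(\xi)=\dist(\xi,Z)$. We use a Whitney partition of unity $\{\pi_i\}$ on $\R^N\setminus Z$, see \cite{Stein}. It has bounded overlap, and there are points $z_i\in Z$ such that
\begin{equation}\label{whit}
|\xi-z_i|\le C\varrho(\xi),\qquad |D^j\pi_i(\xi)|\le C_j\varrho(\xi)^{-j}\qquad\text{for }\xi\in\operatorname{supp}\pi_i .
\end{equation}

\begin{lemma}\label{LemRem}
Let $Z$ have zero $(N-1)$-dimensional Hausdorff measure. Let $h$ be a Banach space valued $C^{n+1}$-function on $\Omega\setminus Z$ whose derivatives of orders $1,\dots,n+1$ are bounded. Then $h$ extends to a $C^n$-function on $\Omega$.
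\end{lemma}

\begin{proof}
Almost every ray issuing from a point outside $Z$ misses $Z$. Hence any two points of $\Omega\setminus Z$ can be joined in $\Omega\setminus Z$ by two segments whose total length is at most twice their distance. So $D^jh$, $j\le n$, are Lipschitz and extend continuously to $\Omega$. The Newton--Leibniz formula relating $D^jh$ and $D^{j+1}h$ holds on a dense set of segments, and by continuity on all of them.
\end{proof}

Fix $n$. We say that a $C^{n+1}$-map $U:\Omega\setminus Z\to C_\gamma(X)$ has \emph{order} $j$ and \emph{weight} $\gamma$ if
$$
\|D^iU(\xi)\|_{C_\gamma(X)}\le C\varrho^{\,j-i},\qquad 0\le i\le n+1 .
$$
The space $X$ may be a space of multilinear operators. Two rules will be used.

First, under a bounded bilinear product, taken pointwise in $t$, both the orders and the weights add.

Second, let $\Phi$ be a smooth map which is bounded together with all its derivatives. For $\gamma>0$, the substitution $w\mapsto\Phi(w(\cdot))$ is of class $C^{n+1}$ from $C_\gamma$ to $C_{(n+2)\gamma}$, with bounded derivatives. This follows from Taylor's formula, see \cite{VG}. Consequently, if $D^iW=O(\varrho^{1-i})$ in $C_\gamma$ for $1\le i\le n+1$, then $\Phi(W)$ has order $0$ and weight $(n+2)\gamma$.

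\section{Main result}\label{s4}

\begin{theorem}\label{ThMain}
Let {\rm(F)} hold, let \eqref{abs} have wide gaps, and let $\Cal K$ be a regular invariant set. For all $n\ge2$, $s\ge s_0$ and $\theta>0$ there exist $N$, a function $h\in C^n(H_N,Q_NH^s)$ and a compact finite-dimensional Lipschitz manifold with boundary $\Cal M$ such that
$$
\Cal K\subset\Cal M\subset\{p+h(p):\ p\in H_N\}
$$
and the following holds.

1) A solution which starts in $\Cal M$ stays in $\Cal M$ as long as it stays in a fixed $H^s$-neighbourhood of $\Cal K$. In particular, its projection solves \eqref{IF}.

2) If $u$ is a solution and $\dist_{H^s}(u(t),\Cal K)\to0$ as $t\to\infty$, then there is a solution $v(t)\in\Cal M$, $t\ge t_0$, with $\|u(t)-v(t)\|_s\le Ce^{-\theta t}$.

3) If $\Cal K$ uniformly attracts a neighbourhood of itself in $H^s$, then $P_N\Cal K$ is asymptotically stable for \eqref{IF}.
\end{theorem}

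We first put $\Cal K$ on a smooth graph. We then use this graph to construct $\Cal M$, and finally we repeat the first construction with $\Cal M$ in place of $\Cal K$.

\begin{proposition}\label{PropN}
Under the assumptions of Theorem \ref{ThMain}, there exist $N$ and $\alpha$, both as large as we wish, and $h\in C^n(H_N,Q_NH^s)$ whose graph contains $\Cal K$. Every $x\in\Cal K$ has a unique backward trajectory $V_x$ in $\Cal K$. For $L=F'(V_x)$, problem \eqref{lin} is solvable as in Definition \ref{DefG} with this $N$ in the window $[\alpha,\alpha+1]$, and the tangent space to the graph at $x$ is
\begin{equation}\label{E}
E(x):=\{w(0):\ w\in C_\alpha(H),\ \ \Dt w+Aw=F'(V_x)w\}.
\end{equation}
\end{proposition}

\begin{proof}
We multiply $F$ by a smooth function of $\|u\|_s^2$ with compact support, equal to $1$ on a ball which contains $\Cal K$ in its interior. Thus we may assume that $F:H^s\to H^{s-1}$ and all its derivatives are globally bounded. Linear equations will be inverted only along paths in this ball. Below, weighted norms are taken in $H^s$ for solutions and in $H^{s-1}$ for right-hand sides.

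\emph{Step 1. The initial approximation.} Let $\Cal V$ be the convex hull of all backward trajectories in $\Cal K$. This is a bounded family. Apply Definition \ref{DefG} with $g=1$ and call the resulting numbers $N_0$ and $\theta_0$. The difference of two trajectories is bounded and solves \eqref{lin} with an admissible $L$ and $y=0$. Hence the trajectory $V_x$ is unique, and
\begin{equation}\label{lip}
\|V_x-V_{x'}\|_{C_{\theta_0}}\le C|P_{N_0}(x-x')|,\qquad x,x'\in\Cal K .
\end{equation}
For $k=1,\dots,n$ we choose successively $N_k\ge N_{k-1}+2$ and a window $[\alpha_k,\theta_k]$ for $N_k$ of length at least $c_n\theta_{k-1}$, with $\alpha_k\ge c_n\theta_{k-1}$. The constant $c_n$ depends only on $n$ and is fixed in Step 2. We put $N=N_n$ and $\alpha=\alpha_n$; these numbers can be taken arbitrarily large.

Let $Z=P_N\Cal K$ and let $\Omega\subset H_N$ be an open ball containing $Z$. By \eqref{lip}, $Z$ is a Lipschitz image of a subset of $H_{N_0}$, so it has zero $(N-1)$-dimensional measure. Write $z_i=P_Nx_i$ in \eqref{whit}, with $x_i\in\Cal K$, and define
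$$
V(\xi)=\sum_i\pi_i(\xi)V_{x_i}\in\Cal V,\qquad \xi\in\Omega\setminus Z .
$$
From \eqref{whit} and \eqref{lip} we get
\begin{equation}\label{V}
\|V(\xi)-V_x\|_{C_{\theta_0}}\le C|\xi-P_Nx|,\qquad \|D^jV(\xi)\|_{C_{\theta_0}}\le C\varrho^{1-j}
\end{equation}
for $x\in\Cal K$ and $j\ge1$. Furthermore, $(\Dt+A)V=F_*:=\sum_i\pi_iF(V_{x_i})$. The maps
$$
F(V)-F_*=\sum_i\pi_i\big(F(V)-F(V_{x_i})\big),\qquad \xi-P_NV(\xi)(0)=\sum_i\pi_i(\xi-z_i)
$$
have order $1$.

We shall construct maps $W_0=V,W_1,\dots,W_n$ such that $W_k-V$ has order $1$ and weight $\theta_k$, and
\begin{equation}\label{reg}
\|D^jW_k(\xi)\|_{C_{\theta_k}}\le C\varrho^{-(j-k-1)_+},\qquad 1\le j\le n+1 .
\end{equation}
For $k=0$ this is \eqref{V}.

\emph{Step 2. The Newton step.} Let $W=W_k$ be given. Let $\Cal G=\Cal G_\xi$ be the solution operator of \eqref{lin} with $L=F'(V(\xi))$ and with $N_{k+1}$ in place of $N$. Off $Z$, the map $\xi\mapsto V(\xi)$ is smooth in the unweighted norm. Therefore $\Cal G_\xi$ depends smoothly on $\xi$, and
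$$
(D\Cal G)(y,\zeta)=\Cal G\big(F''(V)[DV,\Cal G(y,\zeta)],0\big).
$$
By this formula and \eqref{V}, $\Cal G$ preserves the order of its data and increases the weight by at most $(n+2)\theta_0$, provided that all weights remain in the window.

The maps
$$
J=F'(W)-F'(V),\qquad y=F(W)-F'(W)(W-V)-F_*
$$
have order $1$, by the mean value formula and the rules of \S\ref{s3}. We set
$$
Y_0=\Cal G\big(y,P_{N_{k+1}}(\xi-V(\xi)(0))\big),\qquad Y_{i+1}=\Cal G(JY_i,0),
$$
and $W_{k+1}=\widehat W:=V+Y_0+\dots+Y_n$. The term $Y_i$ has order $i+1$. Adding the equations for $V,Y_0,\dots,Y_n$, we obtain
\begin{equation}\label{newton}
(\Dt+A)\widehat W=F(W)+F'(W)(\widehat W-W)+e,\qquad P_{N_{k+1}}\widehat W(\xi)(0)=P_{N_{k+1}}\xi,
\end{equation}
where $e=-JY_n$ has order $n+2$. Up to this error, \eqref{newton} is one step of Newton's method starting from $W$.

Let us check the weights. Every coefficient built from $V$ and $W$ has weight at most $C(n)\theta_k$. Every formula in this step and in the next one is affine in the values of $\Cal G$, that is, two such values are never multiplied. Finally, the number of operations is bounded in terms of $n$. Starting from the weight $\alpha_{k+1}$, we therefore never exceed $\alpha_{k+1}+c_n\theta_k\le\theta_{k+1}$ if $c_n$ is large enough. This fixes $c_n$, and we no longer mention the weights.

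\emph{Step 3. The gain of one derivative.} When \eqref{newton} is differentiated, the two terms $F'(W)DW$ cancel:
\begin{equation}\label{dnewton}
(\Dt+A-F'(W))D\widehat W=F''(W)[DW,\widehat W-W]+De .
\end{equation}
Put $\kappa=k+1$. We prove by induction on $j$ that $U:=D^j\widehat W=O(\varrho^{-(j-\kappa-1)_+})$. Differentiating \eqref{dnewton} a further $j-1$ times gives
\begin{equation}\label{U}
U=\Cal G\big(JU+\Sigma,\ D^j(P_{N_{k+1}}\xi)\big).
\end{equation}
Here $\Sigma$ is a linear combination of the bounded term $D^je$ and of the products
\begin{gather*}
D^i(F'(W))\,D^{j-i}\widehat W,\qquad 1\le i\le j-1,\\
D^a(F''(W))\,D^{b+1}W\,D^c(\widehat W-W),\qquad a+b+c=j-1 .
\end{gather*}
We use the inequality $(a-\kappa)_++(b-\kappa)_+\le(a+b-\kappa)_+$, valid for $a,b\ge0$. Together with \eqref{reg} and the chain rule, it shows that $D^i(F'(W))$ and $D^i(F''(W))$ are $O(\varrho^{-(i-\kappa)_+})$. The negative powers of $\varrho$ in the products are therefore at most
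$$
\begin{array}{ll}
(i-\kappa)_++(j-i-\kappa-1)_+ &\text{for the first kind},\\[2pt]
(j-c-\kappa)_++(c-\kappa)_+ &\text{for the second kind with }1\le c\le j-1,\\[2pt]
(j-\kappa)_+-1 &\text{for the second kind with }c=0 .
\end{array}
$$
In the last line we used that $\widehat W-W=O(\varrho)$. Each of these numbers is at most $(j-\kappa-1)_+$, so $\Sigma=O(\varrho^{-(j-\kappa-1)_+})$.

We already know that $U=O(\varrho^{1-j})$, since $\widehat W-V$ has order $1$. As $J=O(\varrho)$, each substitution into \eqref{U} improves this bound by one power of $\varrho$, until the bound for $\Sigma$ is reached. This proves \eqref{reg} for $k+1$.

\emph{Step 4. The graph.} Put $h(\xi)=Q_NW_n(\xi)(0)$. By \eqref{reg}, its derivatives of orders $1,\dots,n+1$ are bounded. By Lemma \ref{LemRem}, $h$ extends to a $C^n$-function on $\Omega$, and after a cut-off away from $Z$ to all of $H_N$. Since $W_n-V=O(\varrho)$, estimate \eqref{V} gives $h(P_Nx)=Q_Nx$ for $x\in\Cal K$.

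For $j=1$ we have $JU+\Sigma=O(\varrho)$ in \eqref{U}, so $DW_n(\xi)\eta=\Cal G_\xi(0,\eta)+O(\varrho)|\eta|$. Let $w$ solve \eqref{lin} with $L=F'(V_x)$, $y=0$ and $P_Nw(0)=\eta$. Then, by \eqref{V},
$$
\Cal G_\xi(0,\eta)-w=\Cal G_\xi\big((F'(V(\xi))-F'(V_x))w,0\big)=O(|\xi-P_Nx|)|\eta| .
$$
Letting $\xi\to P_Nx$, we get $h'(P_Nx)\eta=Q_Nw(0)$, which is \eqref{E}.
\end{proof}

We now straighten the graph. Take $h$ from Proposition \ref{PropN} with $s+1$ in place of $s$, and write $P=P_N$, $Q=Q_N$, $Z=P\Cal K$. In the coordinates $u=p+h(p)+q$, where $p\in H_N$ and $q\in QH^s$, equation \eqref{abs} reads
\begin{equation}\label{pq}
\dot p=a(p,q),\qquad \dot q+Aq=r(p)+k(p,q),
\end{equation}
with
\begin{align*}
a(p,q)&=-Ap+PF(p+h(p)+q),\\
r(p)&=QF(p+h(p))-Ah(p)-h'(p)a(p,0),\\
k(p,q)&=Q\big[F(p+h(p)+q)-F(p+h(p))\big]-h'(p)\big[a(p,q)-a(p,0)\big].
\end{align*}
The maps $r$ and $k$ are of class $C^{n-1}$ with values in $H^{s-1}$, and $k(p,0)=0$.

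\begin{lemma}\label{LemTan}
We have $r=0$ and $r'=0$ on $Z$. Along a trajectory $p(t)\in Z$, let $\mathbf a(T)$ and $\mathbf e_0(T)$ be the solution operators over a time $T\ge1$ of the equations
$$
\dot\eta=a_p(p(t),0)\eta\qquad\text{and}\qquad \dot\zeta+A\zeta=k_q(p(t),0)\zeta
$$
in $H_N$ and $QH^s$ respectively. Then, uniformly in the trajectory,
\begin{equation}\label{rates}
\|\mathbf a(T)^{-1}\|\le Ce^{\alpha T},\qquad \|\mathbf e_0(T)\|\le Ce^{-(\alpha+1)T}.
\end{equation}
\end{lemma}

\begin{proof}
On $\Cal K$ we have $q\equiv0$, so $r=0$ on $Z$. Let $w$ solve the linearized equation along a trajectory in $\Cal K$. Then $\zeta=Qw-h'(p)Pw$ satisfies
$$
\dot\zeta+A\zeta=r'(p)Pw+k_q(p,0)\zeta .
$$
The spaces \eqref{E} are invariant under the linearized flow, and they are given by $\zeta=0$. Hence $r'=0$ on $Z$. On these spaces $\eta=Pw$ solves the first equation of the lemma, so the first estimate follows from Definition \ref{DefG}.

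For the second estimate, let $w$ solve the linearized equation on $[-T,0]$ with $w(-T)=\zeta_0\in QH^s$. Let $\beta(t)$ be a cut-off function which is $0$ for $t\le-T$ and $1$ for $t\ge1-T$. Put $\tilde w=\Cal G(\beta'w,0)$. Using the weight $\alpha+1$, we get $\|\tilde w(0)\|_s\le Ce^{-(\alpha+1)T}\|\zeta_0\|_s$. The function $\beta w-\tilde w$ solves the homogeneous equation, so its value at $t=0$ lies in the space \eqref{E}. Since $P\tilde w(0)=0$, we conclude that $\zeta(0)=\tilde w(0)$.
\end{proof}

\begin{proposition}\label{PropC}
Under the assumptions of Theorem \ref{ThMain}, there exist $N$, $T>0$ and a map $G$ as in Lemma \ref{LemG}, with $G(u)=0$ whenever $P_Nu$ is close to $P_N\Cal K$, such that the equation
\begin{equation}\label{mod}
\Dt u+Au=F(u)+G(u)
\end{equation}
has a regular invariant set $\Cal M\supset\Cal K$ with the following properties.

1) $\Cal M$ is the graph of a Lipschitz map from a closed ball in $H_N$ to $Q_NH^s$.

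2) Let $\mathsf d(u)$ be the $H^s$-distance from $u$ to the point of $\Cal M$ with the same $P_N$-component. Every solution of \eqref{mod} starting near $\Cal K$ satisfies $\mathsf d(u(T))\le\frac12\mathsf d(u(0))$.

3) Every such solution satisfies $\|u(t)-v(t)\|_s\le Ce^{-\theta t}$ for some solution $v$ of \eqref{mod} on $\Cal M$.
\end{proposition}

\begin{proof}
We use \eqref{pq} with $n=3$ and $\alpha\ge\theta$. Let $\mathbb B\subset H_N$ be a closed ball with $Z$ in its interior. Let $\psi$ be smooth, supported in the interior of $\mathbb B$ and equal to $1$ near $Z$. We consider, for $p\in\mathbb B$, the system
\begin{equation}\label{cut}
\dot p=\psi(p)a(p,q),\qquad \dot q+Aq=\chi(p)r(p)+k(p,q)-M\omega(p)q,
\end{equation}
where $\chi$, $\omega$ and $M$ are chosen below.

\emph{Step 1. The case $\chi=0$.} The set $q=0$ is invariant and carries the flow $\Phi_t$ of the vector field $\psi a(\cdot,0)$. The derivative of the time-$T$ map at $(p,0)$ has the form
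$$
\begin{pmatrix}\mathbf a&\mathbf b\\0&\mathbf e\end{pmatrix},\qquad
\mathbf a=\Phi_T'(p),\qquad
\mathbf e=\exp\Big(-M\int_0^T\omega(\Phi_tp)\,dt\Big)\,\mathbf e_0 .
$$
Here $\mathbf e_0$ is defined as in Lemma \ref{LemTan} along $\Phi_tp$. It depends continuously on $p$ and is independent of $M$ and $\omega$. Put $\lambda=e^{-\theta T}$ and $\mu=\|\mathbf a^{-1}\|^{-1}$. By \eqref{rates}, we can fix $T$ so that $\|\mathbf e_0\|<\frac18\min\{\lambda,\mu\}$ on $Z$, and hence on an open neighbourhood $\Cal O$ of $Z$. Take a smooth $\omega\ge0$ which vanishes near $Z$ and is positive outside $\Cal O$. For large $M$ we then have
\begin{equation}\label{dom}
\|\mathbf e\|\le\tfrac18\min\{\lambda,\mu\}\qquad\text{for all }p\in\mathbb B .
\end{equation}
Fix $M$, and fix $m\ge1$ such that $\|\mathbf a^{-1}\|\le m$ and $\|\mathbf b\|\le m$ on $\mathbb B$.

\emph{Step 2. The perturbation.} Let $\chi$ be equal to $1$ near $Z$ and supported in the $\eb$-neighbourhood of $Z$, with $|\nabla\chi|\le C/\eb$. Since $r=r'=0$ on $Z$, we have $\|\chi r\|_{C^1}\to0$ as $\eb\to0$. Having chosen $\chi$, we replace $h$, in the coordinates and in $a,r,k$, by a $C^\infty$-function with values in a finite-dimensional spectral subspace of $QH$, close to $h$ in $C^2(\mathbb B,H^{s+1})$. In this way we obtain a system \eqref{cut} which is as $C^1$-close as we wish to the system of Step 1. In the variable $u$ it has the form \eqref{mod}, with
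$$
G(u)=(\psi-1)(1+h'(p))a+(\chi-1)r-M\omega q,\qquad p=Pu,\quad q=Qu-h(p).
$$
This map is smooth and vanishes for $p$ near $Z$. Since $a=-APu+PF(u)$ is of finite rank, $G'(u)$ is bounded on every $H^\sigma$, $\sigma\ge0$. So $G$ is as in Lemma \ref{LemG}. Let $\Cal T$ be the time-$T$ map of this system.

\emph{Step 3. Cones.} Put $\kappa=1/(4m^2)$ and $\eta=\lambda\kappa/(8m)$. For two points of the strip $S=\mathbb B\times\{\|q\|_s\le\delta\}$, denote their difference by $(\Delta p,\Delta q)$ and the difference of their images under $\Cal T$ by $(\Delta p',\Delta q')$. There is $\delta_1>0$ such that, if $|\Delta p|\le\delta_1$, $\delta\le\delta_1$ and the perturbation is small, then
\begin{equation}\label{taylor}
\Delta p'=\mathbf a\Delta p+\mathbf b\Delta q+e_1,\qquad \Delta q'=\mathbf e\Delta q+e_2,
\end{equation}
where $|e_1|$ and $\|e_2\|_s$ are at most $\eta(|\Delta p|+\|\Delta q\|_s)$. If $|\Delta p|\ge\delta_1$, then $|\Delta p'|\ge c>0$ for small $\delta$ and small perturbations, because $\Phi_T$ is a diffeomorphism. We fix $\delta$ so small that, in addition, $2\delta\le\kappa\min\{c,\delta_1\}$.

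Say that a pair of points is \emph{in the cone} if $\|\Delta q\|_s\le\kappa|\Delta p|$. We claim the following.

(i) If a pair is in the cone, so is its image, and $\Delta p\ne0$ implies $\Delta p'\ne0$.

(ii) If a pair is not in the cone, then $\|\Delta q'\|_s\le\frac12\lambda\|\Delta q\|_s$.

For $|\Delta p|\ge\delta_1$, both the pair and its image are in the cone by the choice of $\delta$. For $|\Delta p|\le\delta_1$ we use \eqref{dom} and \eqref{taylor}. In the cone they give
$$
|\Delta p'|\ge(\mu-m\kappa-2\eta)|\Delta p|\ge\tfrac\mu2|\Delta p|,\qquad
\|\Delta q'\|_s\le(\tfrac{\mu\kappa}8+2\eta)|\Delta p|\le\tfrac{\mu\kappa}2|\Delta p| .
$$
Outside the cone they give $\|\Delta q'\|_s\le(\lambda/8+2\eta/\kappa)\|\Delta q\|_s$. This proves (i) and (ii). The $q$-component of $\Cal T(p,0)$ tends to zero with the perturbation, so (ii) also shows that $\Cal TS\subset S$.

\emph{Step 4. The invariant graph.} Let $\gamma$ be a $\kappa$-Lipschitz function on $\mathbb B$ with graph in $S$. The $p$-component of $\Cal T(p,\gamma(p))$ defines a continuous map $\mathbb B\to\mathbb B$. It is injective by (i). It is the identity on $\partial\mathbb B$, and hence onto. So $\Cal T$ maps the graph of $\gamma$ onto the graph of a $\kappa$-Lipschitz function $\Gamma\gamma$. Let $(p,q)\in S$ and $(p',q')=\Cal T(p,q)$. Applying \eqref{taylor} to the pair $(p,q)$, $(p,\gamma(p))$, we get
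\begin{equation}\label{half}
\|q'-\Gamma\gamma(p')\|_s\le\big(\tfrac\lambda8+\eta+\kappa(m+\eta)\big)\|q-\gamma(p)\|_s\le\tfrac12\|q-\gamma(p)\|_s .
\end{equation}
Thus $\Gamma$ is a contraction in the uniform norm. Let $\Cal M$ be the graph of its fixed point. Then \eqref{half} gives 2), and it shows that $\Cal M$ contains every set $Y\subset S$ with $\Cal TY=Y$.

As the perturbation tends to zero, both $\Cal M$ and $\Cal K$ approach the set $q=0$. Hence $\Cal K\subset\Cal M$. For the same reason, the images of $\Cal M$ under the semiflow for times in $[0,T]$ lie in $S$. They are $\Cal T$-invariant, so they lie in $\Cal M$. Since $\Cal T\Cal M=\Cal M$, the set $\Cal M$ is a union of complete trajectories of \eqref{mod}. It is compact in $H^s$, and by parabolic smoothing it is bounded in $H^\infty$.

\emph{Step 5. Tracking.} Let $x\in S$. For every $j$, choose $x_j\in\Cal M$ such that $\Cal T^jx_j$ and $\Cal T^jx$ have the same $p$-component. By (i), for each $i\le j$ the points $\Cal T^ix_j$ and $\Cal T^ix$ either coincide or form a pair outside the cone. By (ii), their distance is at most $C\lambda^i$, with $C$ independent of $j$. The trajectory of a limit point of the $x_j$ satisfies 3).
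\end{proof}

\begin{proof}[Proof of Theorem \ref{ThMain}]
Take $G$ and $\Cal M$ from Proposition \ref{PropC}. Equations \eqref{abs} and \eqref{mod} coincide near $\Cal K$, so assertions 1) and 2) hold for $\Cal M$. By Lemma \ref{LemG}, equation \eqref{mod} has wide gaps. We apply Proposition \ref{PropN} to this equation and to the set $\Cal M$, with $s+1$ in place of $s$. This gives a larger $N$ and a $C^n$-function $h$ whose graph contains $\Cal M$. Let $r$ be the corresponding function in \eqref{pq}. By Lemma \ref{LemTan}, $r=r'=0$ on $P_N\Cal M$.

It remains to prove 3). Let $p(t)$ solve \eqref{IF} and put $v=p+h(p)$. As long as $v$ stays in a small neighbourhood of $\Cal K$, we have
$$
\Dt v+Av=F(v)-r(p),\qquad \|r(p)\|_{s-1}\le\eb\,\mathsf d(v),
$$
where $\eb\to0$ as the neighbourhood shrinks. Compare $v$ on $[0,T]$ with the exact solution starting at $v(0)$. Gronwall's inequality and Proposition \ref{PropC} give $\mathsf d(v(t))\le C\mathsf d(v(0))$ on $[0,T]$ and $\mathsf d(v(T))\le\frac34\mathsf d(v(0))$. Hence, as long as $v$ stays in this neighbourhood,
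\begin{equation}\label{defect}
\|r(p(t))\|_{s-1}\le C(3/4)^{t/T}\dist_{H^s}(v(0),\Cal K).
\end{equation}

A compact invariant set which uniformly attracts a neighbourhood is Lyapunov stable. So, for small $\eb_1$, there are $\eb_2<\eb_1$ and $T_1$ such that exact solutions starting $\eb_2$-close to $\Cal K$ remain $\eb_1/2$-close and are $\eb_2/2$-close at time $T_1$. If $v(0)$ is close enough to $\Cal K$, then \eqref{defect} and induction show that $v$ is $\eb_2$-close to $\Cal K$ at all multiples of $T_1$ and $\eb_1$-close at all times. This is Lyapunov stability for \eqref{IF}. The error \eqref{defect} tends to zero, so the $\omega$-limit set of $v$ consists of complete trajectories of \eqref{abs} in the attracted neighbourhood. Such trajectories lie in $\Cal K$.
\end{proof}

\section{Verifying the wide gap condition on the sphere}\label{s5}

We return to \eqref{NS}. Assumption (F) holds with any $s_0>d/2$, and
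$$
F'(b)w=-\Pi\nabla_bw-\Pi\nabla_wb .
$$
The second term is bounded on $H$. The first term is skew-symmetric and of order one.

The eigenvalues of $A$ are $\mu_l=\nu(l+1)(l+d-2)$, $l\ge1$, see \cite{IT}. Therefore the operator
$$
\Lambda=\big(\Delta_H+(d-3)^2/4\big)^{1/2}
$$
has the eigenvalues $l+(d-1)/2$ on $H$. On the space of all vector fields, $\Lambda$ is a pseudodifferential operator of order $1$ with scalar principal symbol $|\xi|$. It commutes with $\Pi$, which is a pseudodifferential operator of order $0$.

We need only two facts from the calculus, see \cite{Tay}. Operators of order $0$ are bounded on all Sobolev spaces. The commutator of operators of orders $m_1,m_2$ has order $m_1+m_2-1$ if their principal symbols $t_1,t_2$ commute; when these symbols are scalar, its principal symbol is $-i\{t_1,t_2\}$. The bounds are continuous in the seminorms of the symbols.

\begin{lemma}\label{LemW}
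For every $b\in H^\infty$ there are a bounded symmetric operator $\varphi=\varphi(b)$ on $H$ and a skew-symmetric operator $\overline B=\overline B(b)$, which preserves each eigenspace of $A$, such that
\begin{equation}\label{conj}
e^{-\varphi}(A+\Pi\nabla_b)e^{\varphi}=A+\overline B+R(b).
\end{equation}
The map $b\mapsto\varphi(b)$ is linear and continuous from $H^\infty$ to $\Cal L(H^\sigma)$ for every $\sigma$. The map $b\mapsto R(b)\in\Cal L(H)$ is continuous and bounded on bounded sets.
\end{lemma}

\begin{proof}
The operator $\nabla_b$ has the scalar principal symbol $i\beta$, where $\beta(x,\xi)=\xi\cdot b(x)$. The Hamiltonian flow $g_\tau$ of $|\xi|$ is the geodesic flow, which is $2\pi$-periodic. Put
$$
\bar\beta=\frac1{2\pi}\int_0^{2\pi}\beta\circ g_\tau\,d\tau,\qquad
\sigma_b=\frac1{4\pi\nu|\xi|}\int_0^{2\pi}\tau\,(\beta-\bar\beta)\circ g_\tau\,d\tau .
$$
Integration by parts gives
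\begin{equation}\label{hom}
\{\nu|\xi|^2,\sigma_b\}=\beta-\bar\beta,\qquad \{|\xi|,\bar\beta\}=0 .
\end{equation}
The function $\sigma_b$ is real and homogeneous of degree $0$. It is the only solution of the first equation with zero mean along geodesics, and hence it is even in $\xi$. Choose a real symmetric operator $S$ of order $0$ with the scalar principal symbol $\sigma_b$, depending linearly and continuously on $b$. We set
$$
\varphi=\Pi S\Pi,\qquad B=\Pi\nabla_b\Pi,\qquad \widetilde B=B+[A,\varphi].
$$
The operator $\widetilde B$ is skew-symmetric. It equals $\Pi Y\Pi$, where $Y=\nabla_b+[\nu\Delta_H,S]$ has order $1$ and, by \eqref{hom}, the scalar principal symbol $i\bar\beta$.

The principal symbols of $\varphi$, $B$ and $[A,\varphi]$ are scalar multiples of the principal symbol of $\Pi$, so they commute. Hence $[B,\varphi]$ and $[[A,\varphi],\varphi]$ are bounded. We apply the identity
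$$
e^{-\varphi}Xe^{\varphi}=X+\int_0^1e^{-\tau\varphi}[X,\varphi]e^{\tau\varphi}\,d\tau
$$
once for $X=B$ and twice for $X=A$. It follows that $e^{-\varphi}(A+B)e^\varphi-A-\widetilde B$ is bounded.

By the second identity in \eqref{hom}, $[\Lambda,\widetilde B]=\Pi[\Lambda,Y]\Pi$ has order $0$. Therefore
$$
e^{i\tau\Lambda}\widetilde Be^{-i\tau\Lambda}-\widetilde B=i\int_0^\tau e^{i\tau'\Lambda}[\Lambda,\widetilde B]e^{-i\tau'\Lambda}\,d\tau'
$$
is bounded. We average this identity over $\tau\in[0,2\pi]$. The eigenvalues of $\Lambda$ on $H$ differ by integers, so the average of the first term is $\overline B:=\sum_l\Pi_l\widetilde B\Pi_l$, where $\Pi_l$ are the eigenprojectors of $A$. Thus $\overline B-\widetilde B$ is bounded, and \eqref{conj} follows.
\end{proof}

\begin{proposition}\label{PropS}
The Navier--Stokes equations on $S^d$ have wide gaps.
\end{proposition}

\begin{proof}
Fix $\Cal V$ and $C_0$. An admissible operator has the form $L(t)=-\Pi\nabla_{b(t)}+K_1(t)$, where $b=(V_1+V_2)/2$ and $K_1$ is uniformly bounded on $H$. In \eqref{lin} we substitute $w=e^{\varphi(t)}z$, where $\varphi(t)=\varphi(b(t))$. This is legitimate because, by parabolic regularity, $w$ is locally in $L^2(H^2)$ and $\Dt w$ is locally in $L^2(H)$. Since $b$ and $\Dt b$ are bounded in $H^\infty$, Lemma \ref{LemW} gives
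\begin{equation}\label{z}
\Dt z+Az+\overline B(t)z=R_1(t)z+\tilde y,\qquad \tilde y=e^{-\varphi}y .
\end{equation}
Here $\|R_1(t)\|\le L_0$ and $\|\varphi(t)\|\le L_0$, with $L_0$ depending only on $\Cal V$ and $C_0$.

Let $P=P_N$ be the projector onto the eigenspaces of $\mu_1,\dots,\mu_l$, and let $Q=1-P$. Put $\Gamma=(\mu_{l+1}-\mu_l)/3$, which tends to infinity with $l$, and take $\theta\in[\mu_l+\Gamma,\mu_l+2\Gamma]$. On the $j$th eigenspace, the propagator of the left-hand side of \eqref{z} is $e^{-\mu_j(t-\tau)}$ times an orthogonal map. We solve for $Pz$ backwards from $t=0$ and for $Qz$ forwards from $t=-\infty$. This shows that the problem
$$
\Dt z+Az+\overline Bz=y_1,\qquad Pz(0)=\eta
$$
has a unique solution in $C_\theta(H)$, and that
$$
\|z\|_{C_\theta}\le|\eta|+2\Gamma^{-1}\|y_1\|_{C_\theta},\qquad \|Qz(0)\|_0\le\Gamma^{-1}\|y_1\|_{C_\theta}.
$$
Let $\Gamma\ge4L_0$. By the contraction principle, \eqref{z} has a unique solution in $C_\theta(H)$ with $Pz(0)=\eta$. It depends linearly on $(\eta,\tilde y)$ and satisfies
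$$
\|z\|_{C_\theta}\le2|\eta|+4\Gamma^{-1}\|\tilde y\|_{C_\theta},\qquad
\|Qz(0)\|_0\le2\Gamma^{-1}\big(L_0|\eta|+\|\tilde y\|_{C_\theta}\big).
$$

It remains to choose $\eta$ so that $Pw(0)=\xi$, that is,
$$
Pe^{\varphi(0)}\eta+Pe^{\varphi(0)}Qz(0)=\xi .
$$
Since $\varphi(0)$ is symmetric, $Pe^{\varphi(0)}P\ge e^{-L_0}$ on $H_N$. The second term is an affine function of $\eta$ whose linear part has norm at most $2L_0e^{L_0}\Gamma^{-1}$. For large $l$ this equation therefore has a unique solution, and $|\eta|\le C(|\xi|+\|y\|_{C_\theta})$. Thus Definition \ref{DefG} is satisfied with $\alpha=\mu_l+\Gamma$ for all large $l$.
\end{proof}

\section{Examples and concluding remarks}\label{s6}

We first deduce the results announced in the introduction.

\begin{proof}[Proof of Theorem \ref{ThA}]
For $\sigma\ge0$ we have $\|\Pi\nabla_uu\|_{\sigma-1}\le C\|u\|_{L^\infty}\|u\|_\sigma$. Hence a smooth solution with $\|u\|_{L^\infty}\le R$ satisfies
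$$
\frac d{dt}\|u\|_\sigma^2+\|u\|_{\sigma+1}^2\le C_{R,\sigma}(1+\|u\|_\sigma^2).
$$
By the uniform Gronwall lemma and induction on integer $\sigma$, all its Sobolev norms are bounded after unit time by constants independent of the solution. By the Arzel\`a--Ascoli theorem, $\Cal K_R$ is a regular invariant set, and every solution as in assertion 2) converges to it in $H^s$. (If $\Cal K_R$ is empty, there are no such solutions.) It remains to apply Proposition \ref{PropS} and Theorem \ref{ThMain}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorB}]
For $d=2$ the global attractor $\Cal A$ is bounded in $H^\infty$ and attracts bounded sets in every $H^s$, see \cite{T97,IKX}. So $\Cal A=\Cal K_R$ for large $R$, and Theorem \ref{ThA} gives the first assertion.

Let $\Cal O\subset H_N$ be the basin of attraction of $P_N\Cal A$ for \eqref{IF}. We claim that this open set is contractible. A map of a sphere into $\Cal O$ can be pushed by the flow into a small neighbourhood of $P_N\Cal A$, and then lifted by $p\mapsto p+h(p)$ to a neighbourhood of $\Cal A$. Extend the lift to a map of a ball into $H^s$ and apply the Navier--Stokes semigroup for a long time. The ball ends up near $\Cal A$, and its boundary stays near $\Cal A$ throughout. Projecting by $P_N$, we see that all homotopy groups of $\Cal O$ vanish, which proves the claim.

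By a theorem of Stallings \cite{St}, the product of a contractible open manifold of dimension $N\ge4$ with $\R$ is diffeomorphic to $\R^{N+1}$. We add the equation $\dot y=-y$ to \eqref{IF} and transport the resulting system from $\Cal O\times\R$ to $\R^{N+1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThC}]
We use the standard class of Leray--Hopf solutions, which are weakly continuous in $H$ and satisfy the energy inequality starting from almost every time, see \cite{FT}. Clearly c) implies b).

Assume b), and let $u$ be a complete trajectory in $\Cal A_w$. Since $u$ is bounded in $H$, the equation shows that $P_Nu$ is Lipschitz in time. By b), $u$ itself is Lipschitz in time with values in $H$, with a constant independent of $u$. For almost every $t$ and all $\tau>0$, the energy inequality gives
$$
\int_t^{t+\tau}\|u\|_1^2\,dt'\le\tfrac12\big(\|u(t)\|_0^2-\|u(t+\tau)\|_0^2\big)+\int_t^{t+\tau}(f,u)\,dt'\le C\tau .
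$$
So $\|u(t)\|_1^2\le C$ for almost every $t$, and by weak continuity for every $t$. This is a).

Assume a), say $\|u\|_1\le R_1$ on $\Cal A_w$. Then $\Cal A_w$ consists of strong solutions and is bounded in $H^\infty$, so it equals $\Cal K_R$ for all large $R$. We recall why it attracts in $H^s$; compare \cite{Rosa}. Let $u_j$ be Leray--Hopf solutions on $[-t_j,\infty)$, $t_j\to\infty$, which are uniformly bounded in $H$. A subsequence converges in $L^2_{loc}(H)$, and weakly in $H$ at each time, to a trajectory $u$ in $\Cal A_w$. This trajectory satisfies the energy equality. Hence, along a further subsequence and for almost all $t'<t''$,
$$
\limsup_{j\to\infty}\int_{t'}^{t''}\|u_j\|_1^2\,dt\le\int_{t'}^{t''}\|u\|_1^2\,dt\le R_1^2(t''-t').
$$
Let $\tau$ be less than the existence time of strong solutions with data of $H^1$-norm at most $R_1+1$. Take $t',t''\in(-\tau,-\tau/2)$. For large $j$ we have $\|u_j(t)\|_1\le R_1+1$ for a set of $t\in(t',t'')$ of positive measure. By weak--strong uniqueness and smoothing, $u_j(0)$ is bounded in $H^\infty$, so $u_j(0)\to u(0)$ in every $H^s$.

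Thus every Leray--Hopf solution is eventually smooth and converges to $\Cal A_w$ in $H^s$, uniformly for initial data in a bounded set. Theorem \ref{ThA} now gives c).
\end{proof}

The next example shows that wide gaps can also come from spatial averaging.

\begin{example}\label{ExH}
Consider the hyperviscous Navier--Stokes equations
$$
\Dt u+\nu(-\Delta)^{3/2}u+\Pi(u\cdot\nabla u)=f
$$
on the torus $(\R/2\pi\mathbb Z)^3$, for divergence-free fields with zero mean and a smooth force. They are globally well posed and have a global attractor which is bounded in $H^\infty$. A Lipschitz IM was constructed by Gal and Guo \cite{GG}. We show that the equations have wide gaps. By Theorem \ref{ThMain}, they then have $C^n$-smooth IFs for all $n$, with exponential tracking of all solutions.

Here $A=\nu(-\Delta)^{3/2}$, and (F) holds. An admissible operator has the form $L=-B+K_1$, where $B=\Pi(b(t)\cdot\nabla)$, the field $b(t)$ has zero mean and is bounded in $H^\infty$, and $K_1$ is bounded. We use the following lemma of Mallet-Paret and Sell \cite{MPS}: for any $m,\rho>0$ there are arbitrarily large integers $\lambda$ such that distinct points $k\in\mathbb Z^3$ of the shell $\big||k|^2-\lambda\big|\le m$ are more than $\rho$ apart.

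Let $P_N$ project onto the modes with $|k|^2\le\lambda$. Let $\theta$ lie in the middle third of the interval $[\nu\lambda^{3/2},\nu(\lambda+1)^{3/2}]$, whose length tends to infinity. Put $J=|A-\theta|^{-1/2}$ and $\Lambda=(-\Delta)^{1/2}$. The squared symbol of $J\Lambda^{1/2}$ satisfies
$$
\frac{|k|}{\big|\nu|k|^3-\theta\big|}\le\frac{C}{1+\big||k|^2-\lambda\big|}.
$$
The operator $\Lambda^{-1/2}B\Lambda^{-1/2}$ is uniformly bounded. Its compression to the shell involves only the Fourier coefficients of $b$ with frequency larger than $\rho$, so its norm tends to zero as $\rho\to\infty$. Also $\|JK_1J\|\le C\lambda^{-1/2}$. Hence $\|JL(t)J\|\le\frac12$ for suitable large $m$, $\rho$ and $\lambda$.

By Plancherel's theorem in time, $J^{-1}(\Dt+A)^{-1}J^{-1}$ has norm at most $1$ in $L^2(\R,e^{2\theta t}dt;H)$. We extend right-hand sides by zero to $t>0$ and write \eqref{lin} as
$$
w=(\Dt+A)^{-1}(Lw+y)+e^{-tA}\xi .
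$$
The contraction principle, applied to $J^{-1}w$, gives unique solvability in the weighted $L^2$-space on $\R_-$. To pass to $C_\theta(H)$, shorten the window by $1$ at each end and split $y$ into pieces supported in $[-j-1,-j]$. Using the weights $\theta\pm1$ and the local parabolic estimate, we bound the contribution of the $j$th piece to $\|w(t)\|_0$ by $Ce^{\theta|t|}e^{-|j-|t||}\|y\|_{C_\theta}$. These bounds are summable in $j$. Uniqueness holds because $C_\theta(H)$ is contained in the $L^2$-space with weight $\theta+1$.
\end{example}

\begin{remark}
By Lemma \ref{LemG}, terms of order zero do not affect the wide gap property. So Theorem \ref{ThA} remains true if one adds a Coriolis force or Ekman damping. It also remains true if $\Delta_H$ is replaced by the Ebin--Marsden Laplacian, which differs from it by a constant on $H$.
\end{remark}

\begin{remark}
Let us state what is not proved. For $d\ge3$ we do not prove regularity: Theorem \ref{ThA} concerns bounded solutions, and Theorem \ref{ThC} is an equivalence. The smooth graph is not claimed to be invariant; only the Lipschitz manifold $\Cal M$ inside it is locally invariant. The dimension $N$ grows rapidly with $n$, and we do not obtain $C^\infty$-smooth IFs. Finally, \S\ref{s5} depends on the periodicity of the geodesic flow. It does not apply to the classical Navier--Stokes equations on a flat torus or in a general bounded domain, and Theorem \ref{ThMain} does not cover those spatial averaging problems in which the gaps stay bounded.
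\end{remark}

\end{document}
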